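\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Coh}{\mathfrak{Coh}}
\newcommand{\Bun}{\mathfrak{Bun}}
\newcommand{\Tor}{\mathfrak{Tor}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\rb}{\mathrm{b}}
\newcommand{\rt}{\mathrm{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
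\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Modular perverse sheaves on the stack of coherent sheaves]{Modular perverse sheaves with nilpotent singular support on the stack of coherent sheaves on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study perverse sheaves with nilpotent singular support on the stack of coherent sheaves on a smooth projective complex curve, for any genus and for coefficients in an algebraically closed field of any characteristic. We show (1) that the simple ones are the constituents of inductions of cuspidal automorphic sheaves, or of their modular reductions, and of local systems on the stack of length one sheaves, (2) that they are parametrized by multisets of triples (irreducible local system, rank, degree), from which one reads off the leading component of the singular support, and (3) that the diagonal blocks of the decomposition matrix and, for the trivial local system, of the matrix of characteristic cycles are computed by tilting modules for general linear groups. The main tool is a geometric form of the highest derivative of Bernstein and Zelevinsky.
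\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For an elliptic curve and coefficients of characteristic zero, Hennecart \cite{Hen21} determined the simple perverse sheaves with nilpotent singular support on the stack of coherent sheaves: they are the constituents of inductions of local systems. He also proved that the characteristic cycles of the spherical Eisenstein sheaves of Schiffmann \cite{Sch12} are unitriangular with respect to the components of the global nilpotent cone. His arguments rest on Atiyah's classification of bundles and on the decomposition theorem. In higher genus, the bijectivity of the characteristic cycle map on spherical Eisenstein sheaves is recorded as a conjecture in \cite{Hen22}, and Yuan \cite[Theorem B]{Yua26} has recently derived it from a further conjecture, again in characteristic zero.

The subject of this paper is the same classification problem for coefficients of arbitrary characteristic $\ell$, on a curve of any genus. For $\ell>0$, induced complexes are no longer semisimple and simple sheaves of characteristic zero have reducible reductions. The local model of the rank zero case is the modular Springer theory of $\mathfrak{gl}_d$ \cite{Jut09,Mau14,AHJR16}. Modular sheaves on stacks of torsion sheaves and on Drinfeld's compactifications are studied in \cite{MM20} and \cite{ADR25}. We do not know of an earlier modular classification, even for elliptic curves. Our answer resembles Zelevinsky's classification for $p$-adic general linear groups \cite{BZ77,Zel80} and its modular version \cite{Vig98}, from which we borrow the vocabulary.

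\subsection{The main results}
Let $X$ be a smooth connected projective complex curve of genus $g$, and let $\kk$ be an algebraically closed field of characteristic $\ell\geq0$. All local systems and perverse sheaves have coefficients in $\kk$. Put $\Z^+=\{(r,d)\in\Z^2\mid r>0,\text{ or }r=0<d\}$. For $\alpha\in\Z^+$, let $\Coh_\alpha$ be the stack of coherent sheaves whose rank and degree are given by $\alpha$, and let $\sN_\alpha\subset T^*\Coh_\alpha$ be the global nilpotent cone. The induction product is written $\sF*\sG$; its first factor is evaluated on the quotient and its second factor on the subsheaf.

\subsubsection{Perverse sheaves with nilpotent singular support}
Let $E$ be an irreducible local system on $X$, of rank $m_E$. If $\ell=0$, let $\Aut^d_E$ be the intermediate extension to $\Coh_{(m_E,d)}$ of the Hecke eigensheaf constructed in \cite{FGV02,Gai04}. If $\ell>0$, then $E$ lifts to characteristic zero (Section \ref{modular}). We fix a lift $\tilde E$ and let $\Aut_E^d$ be a modular reduction of $\Aut^d_{\tilde E}$. When $m_E=1$, the sheaf $\Aut^d_E$ is a local system of rank one.

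\begin{theorem}\label{mainchar}
A simple perverse sheaf on $\Coh_\alpha$ has nilpotent singular support if and only if it is a constituent of an induction product whose factors are sheaves $\Aut_E^d$ and irreducible local systems on $\Coh_{(0,1)}$.
\end{theorem}

On an elliptic curve every irreducible local system has rank one. So the case $g=1$, $\ell=0$ is the characterization given in \cite[Theorem 1.3]{Hen21}.

\subsubsection{Parametrization of the simple perverse sheaves}
A \emph{vector partition} of $\alpha$ is a multiset $\beta$ of elements $(r_i,d_i)$ of $\Z^+$ with sum $\alpha$. We list its parts in decreasing lexicographic order and write $\beta_{\leq i}$ for the sum of the first $i$ of them. Vector partitions index the irreducible components $\Lambda_\beta$ of $\sN_\alpha$; this is a renormalization of Bozec's Jordan types (Section \ref{types}).

We write $\beta\leq\gamma$ if $\rk\beta_{\leq i}\leq\rk\gamma_{\leq i}$ for all $i$ and if, in case these are all equalities, $\deg\beta_{\leq i}\leq\deg\gamma_{\leq i}$ for all $i$. In that case we say that $\beta$ and $\gamma$ \emph{have the same ranks}. We write $\beta\preceq\gamma$ if $\beta\leq\gamma$ and if, in case they have the same ranks, $\beta_{\leq i}=\gamma_{\leq i}$ whenever $r_i>r_{i+1}$.

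A \emph{segment} is a triple $(E,r,d)$, where $E$ is an isomorphism class of irreducible local systems on $X$ and $(r,d)\in\Z^+$. Its class is $(m_Er,d)$. A \emph{multisegment} $\m$ is a finite multiset of segments, and its class is the sum of their classes. We obtain a vector partition $\beta(\m)$ by replacing each segment $(E,r,d)$ with $m_E$ vectors of rank $r$ whose degrees have sum $d$ and differ by at most one, and discarding zero vectors.

Let $\m_{E,r}$ be the decreasing sequence of the degrees $d$ of the segments of $\m$ with given $E$ and $r$. For $r=0$ we pad it with zeros as needed. We write $\m\trianglelefteq\m'$ if, for all $(E,r)$, the sequences $\m_{E,r}$ and $\m'_{E,r}$ have the same length and sum and the second dominates the first.

To each segment we attach a simple perverse sheaf $\sS(E,r,d)$, which we call a \emph{Speh sheaf} by analogy with the residual spectrum of $\GL_n$ \cite{MW89}. Number the segments $(E_i,r_i,d_i)$ of $\m$ in any way such that $r_1\geq\dots\geq r_s$, and put $m_i=m_{E_i}$. The \emph{standard complex} of $\m$ is
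\begin{equation}\label{standard}
\sM(\m)=\sS(E_1,r_1,c_1)*\dots*\sS(E_s,r_s,c_s),\qquad
c_i=d_i+(g-1)m_i\Big(\sum_{j>i}m_jr_j-r_i\sum_{j<i}m_j\Big).
\end{equation}

\begin{theorem}\label{mainbij}
There is a canonical bijection $\m\mapsto\sS(\m)$ from the multisegments of class $\alpha$ to the isomorphism classes of simple perverse sheaves on $\Coh_\alpha$ with nilpotent singular support. It has the following properties.
\begin{enumerate}
\item The singular support of $\sS(\m)$ contains $\Lambda_{\beta(\m)}$, and all its components $\Lambda_\gamma$ satisfy $\beta(\m)\preceq\gamma$.
\item The sheaf $\sS(\m)$ occurs exactly once in $\sM(\m)$. If $\sS(\m')$ occurs in $\sM(\m)$, then either $\beta(\m)<\beta(\m')$, or $\beta(\m)=\beta(\m')$ and $\m\trianglelefteq\m'$.
\end{enumerate}
\end{theorem}

\subsubsection{Characteristic cycles and decomposition numbers}
A multisegment involving only the trivial local system is the same thing as a vector partition $\beta$. We then write $\sS(\beta)$ for $\sS(\m)$ and $\beta_{(r)}$ for $\m_{E,r}$.

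A decreasing sequence $\lambda$ of $p$ integers is a dominant weight of $\GL_p$ over $\kk$. Let $\Delta(\lambda)$ be the Weyl module and $\mathrm T(\lambda)$ the indecomposable tilting module of highest weight $\lambda$. Put $\mathrm A(\lambda)=\bigotimes_{i=1}^p(\bigwedge^i\kk^p)^{\otimes(\lambda_i-\lambda_{i+1})}$, where $\lambda_{p+1}=0$. We write $(\mathrm A(\mu):\mathrm T(\lambda))$ for the multiplicity as a direct summand and $(\mathrm T(\mu):\Delta(\lambda))$ for the multiplicity in a Weyl filtration. Both are zero by convention if $\lambda$ and $\mu$ have different lengths.

\begin{theorem}\label{mainmult}
\begin{enumerate}
\item We have $CC(\sS(\beta))=\sum_{\gamma\succeq\beta}c_{\beta\gamma}[\Lambda_\gamma]$ with $c_{\beta\beta}=1$. If $\beta$ and $\gamma$ have the same ranks, then
\[
c_{\beta\gamma}=\prod_{r\geq0}\big(\mathrm A(\gamma_{(r)}):\mathrm T(\beta_{(r)})\big).
\]
\item Let $\ell>0$, and let $\tilde\m$ be obtained from $\m$ by replacing each $E$ with $\tilde E$. Then $\sS(\tilde\m)$ has a modular reduction $\overline{\sS(\tilde\m)}$, all of whose constituents $\sS(\m')$ satisfy $\beta(\m)\preceq\beta(\m')$. If $\beta(\m)$ and $\beta(\m')$ have the same ranks, then
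\[
\big[\overline{\sS(\tilde\m)}:\sS(\m')\big]=\prod_{E,r}\big(\mathrm T(\m'_{E,r}):\Delta(\m_{E,r})\big).
\]
\end{enumerate}
\end{theorem}

Thus $\sS(\beta)\leftrightarrow\Lambda_\beta$ is a unitriangular correspondence, as in \cite[Theorem 1.2]{Hen21}, for every $g$ and $\ell$. The multiplicities depend on $\ell$, and no prime behaves like characteristic zero. Indeed, on every curve and for every $\ell>0$, the reduction of the characteristic zero sheaf indexed by $\{(1,\ell-2),(1,0)\}$ contains $\sS(\{(1,\ell-1),(1,-1)\})$. We do not compute the entries of the two matrices for vector partitions with different ranks.

\subsection{Strategy of proof}
\subsubsection{Theorem \ref{mainbij}}
Suppose that the Higgs fields in the singular support of a simple sheaf have nilpotency order at most $k$, with equality somewhere. We pull the sheaf back to the stack of sheaves with a section and apply $k$ of the Fourier transforms in Laumon's construction \cite{Lau87,Lau95,FGV02}, read backwards. A microlocal estimate shows that this leads to a simple sheaf with nilpotent singular support, in rank smaller by $k$. This \emph{highest derivative} is injective and satisfies a Leibniz rule, over any field of coefficients. The link between Fourier coefficients and singular support that we exploit is close in spirit to \cite{FR22,NT22,Lys22}.

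By induction on the rank, the theorem reduces to the case of torsion sheaves, which we treat with polynomial functors, and to the existence of Speh sheaves. We construct the latter over $\C$ and reduce them modulo $\ell$.

\subsubsection{Theorems \ref{mainchar} and \ref{mainmult}}
The highest derivative preserves microlocal multiplicities and decomposition numbers. This reduces Theorem \ref{mainmult} to Schur algebras. Theorem \ref{mainchar} then follows from its characteristic zero case by reduction.

\subsection{Contents of the paper}
Section \ref{cone} collects facts on nilpotent Higgs sheaves, and Section \ref{torsion} treats the rank zero case. Derivatives are studied in Section \ref{derivatives}. Section \ref{classification} deduces the classification from the existence of Speh sheaves, which is proved in Section \ref{speh}. The main theorems are assembled in Section \ref{proofs}.

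\subsection{Notations and conventions}
We write $K$ for the canonical bundle, $\Bun\subset\Coh$ for the stack of vector bundles, and $\Tor_d=\Coh_{(0,d)}$. The transpose of a partition $\lambda$ is $\lambda^\top$. We write $\beta=\beta^\rb\sqcup\beta^\rt$ and $\m=\m^\rb\sqcup\m^\rt$ for the decompositions into terms of positive rank and of rank zero.

Complexes are taken in the analytic topology, and are bounded and constructible on each open substack of finite type. The \emph{constituents} of $\sK$ are the simple subquotients of its perverse cohomology sheaves. We write $[\sK:\sS]$ for the sum of the multiplicities of $\sS$ in these sheaves; it can be computed on any open substack meeting the support of $\sS$. The singular support $SS(\sK)$ is the union of those of the constituents. We omit all cohomological shifts that depend only on the connected component.

Let $p$ and $q$ send an exact sequence $0\to A\to F\to Q\to0$ to $F$ and to $(Q,A)$. Then $\sF*\sG=p_!q^*(\sF\boxtimes\sG)$ and $\Res=q_!p^*$. As $p$ is proper and $q$ is smooth, every point of $SS(\sF*\sG)$ is an extension of a Higgs sheaf in $SS(\sF)$ by a Higgs sheaf in $SS(\sG)$.

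For a line bundle $L$, the notation $L\ll0$ means that $\deg L$ is below a bound depending only on the vector partitions, or on the bounded family of sheaves, under discussion.

\section{The global nilpotent cone}\label{cone}

\subsection{Types of nilpotent Higgs sheaves}\label{types}
Let $(F,\theta)$ be a nilpotent Higgs sheaf of rank $n$, and let $\kappa_i=[\ker\theta^i]\in\Z^2$. We define its \emph{type} $\beta$ by
\begin{equation}\label{deftype}
\beta_{\leq i}=\kappa_i+\big(0,(g-1)\,i\,(n-\rk\kappa_i)\big).
\end{equation}
The Higgs field embeds $(\ker\theta^{i+1}/\ker\theta^i)\otimes K^{-1}$ in $\ker\theta^i/\ker\theta^{i-1}$. The classes $\alpha_i\in\Z^+\cup\{0\}$ of the cokernels form the Jordan type of \cite{Boz17}. The difference between the $i$-th and $(i+1)$-st parts of $\beta$ has the same rank as $\alpha_i$, and equals $\alpha_i$ when this rank is zero. Hence \eqref{deftype} is a bijection between Jordan types and vector partitions. By \cite[Corollary 2.5]{Boz17}, the Higgs sheaves of type $\beta$ form an irreducible locally closed substack, and the closures $\Lambda_\beta$ are the irreducible components of the Lagrangian $\sN_\alpha$.

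Under specialization, $\kappa_i$ can only increase in the lexicographic order. So all points of $\Lambda_\beta$ have type $\geq\beta$; compare the order used in \cite{SS18}. We say that a complex \emph{has types $\geq\beta$} if all points of its singular support are nilpotent of type $\geq\beta$. If moreover one of them has type $\beta$, then the singular support contains $\Lambda_\beta$.

The \emph{generic order} of $(F,\theta)$ is the nilpotency order of $\theta$ at the generic point of $X$. It is the number of parts of $\beta^\rb$. We let $\sN_{\leq k}$ be the set of nilpotent Higgs sheaves which have generic order $<k$ or satisfy $\theta^k=0$. An extension of a point of $\sN_{\leq a}$ by a point of $\sN_{\leq b}$ lies in $\sN_{\leq a+b}$.

\subsection{Extensions and quotients}
Let $\beta'$ and $\beta''$ be vector partitions. Define $\hat\beta'$ by adding $(g-1)\sum_{(r'',d'')\in\beta''}\min(r',r'')$ to the degree of each part $(r',d')$ of $\beta'$. Define $\hat\beta''$ by subtracting $(g-1)\sum_{(r',d')\in\beta'}\min(r',r'')$ from the degree of each part $(r'',d'')$ of $\beta''$.

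\begin{lemma}\label{extension}
Let $0\to A\to F\to Q\to0$ be an exact sequence of nilpotent Higgs sheaves. If $Q$ has type $\geq\hat\beta'$ and $A$ has type $\geq\hat\beta''$, then $F$ has type $\geq\beta=\beta'\sqcup\beta''$. The last inequality is strict if one of the first two is.
\end{lemma}

\begin{proof}
Fix $i,j\geq0$, and put $R'=\rk Q-\rk\kappa_j(Q)$ and $R''=\rk A-\rk\kappa_i(A)$. The map $\theta^j$ sends the preimage of $\ker\theta_Q^j$ to $(A/\ker\theta_A^i)\otimes K^j$, with kernel contained in $\ker\theta^{i+j}$. So, lexicographically,
\[
\kappa_{i+j}(F)\geq\kappa_j(Q)+\kappa_i(A)-(0,2(g-1)jR'').
\]
Taking ranks settles the lemma unless the types of $Q$, $A$, $F$ have the same ranks as $\beta'$, $\beta''$, $\beta$. In the remaining case, choose $(i,j)$ so that the first $i+j$ parts of $\beta$ are the first $j$ parts of $\beta'$ and the first $i$ parts of $\beta''$. Then
\[
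\deg(\hat\beta'_{\leq j}+\hat\beta''_{\leq i})=\deg\beta_{\leq i+j}+(g-1)(jR''-iR').
\]
With \eqref{deftype}, this gives $\deg\kappa_{i+j}(F)\geq\deg\beta_{\leq i+j}-(g-1)(i+j)(R'+R'')$, which is the required inequality. Every value of $i$, of $j$ and of $i+j$ occurs in such a pair, and the assertion on strictness follows.
\end{proof}

Given $k$ and a line bundle $L$, we put
\[
L_i=L\otimes K^{-i},\qquad l=\deg L-(k-1)(g-1).
\]
If $\beta$ has $k$ parts, all of positive rank, we obtain $\beta^-$ by subtracting $(1,l)$ from each part and discarding zero vectors. If $\m=\m^\rb$ and $\beta(\m)=\beta$, we obtain $\m^-$ by replacing each $(E,r,d)$ with $(E,r-1,d-m_El)$. For $L\ll0$ this is a multisegment, and $\beta(\m^-)=\beta^-$.

\begin{lemma}\label{quotient}
Let $(F,\theta)$ have type $\beta$ and satisfy $\theta^k=0$. Let $s:L\to F$ be such that $\theta^{k-1}s$ is injective, and let $W\simeq L_0\oplus\dots\oplus L_{k-1}$ be the Higgs subsheaf generated by $s$. Then $F/W$ has type $\beta^-$.
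\end{lemma}

\begin{proof}
At the generic point, $W$ is a free module over $\C(X)[\theta]/\theta^k$, hence a direct summand of $F$. The cokernel of $\theta^i$ on $W$ is torsion-free, so it embeds in the cokernel of $\theta^i$ on $F$. By the snake lemma, $\kappa_i(F)=\kappa_i(W)+\kappa_i(F/W)$. Formula \eqref{deftype} is additive, and $W$ has $k$ parts equal to $(1,l)$.
\end{proof}

\begin{lemma}\label{points}
\begin{enumerate}
\item If $\beta=\beta^\rb$ has $k$ parts, there is a Higgs bundle $(F,\theta)$ of type $\beta$ with the following property. For $L\ll0$ and general $s:L\to F$, we have $\theta^{k-1}s\neq0$, and $s,\theta s,\dots,\theta^{k-2}s$ are independent in every fibre.
\item For any $\beta$ and any Higgs bundle $V$ of type $\beta^\rb$, some extension of $V$ by a torsion Higgs sheaf of type $\beta^\rt$ has type $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_i(G)=\bigoplus_{0\leq u<i}G\otimes K^{-u}$, with the shift as Higgs field. The only nonzero entry of its Jordan type is $\alpha_i=[G]$.

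(1) Start from a sum of Higgs bundles $J_i(G_i)$ with $G_k\neq0$. Near a point with coordinate $z$, it has a summand $B=\mathcal O[\theta]/\theta^k$. For $0<i<k$, replace $B$ with the ideal $(z-\theta,\theta^{k-i})$. This lowers $\deg\kappa_u$ by $\max(0,u-i)$ for $u\leq k$. So it adds $(0,1)$ to $\alpha_i$ and subtracts $(0,1)$ from $\alpha_k$. Suitable $G_i$ and such modifications at distinct points therefore produce the type $\beta$.

Suppose $k\geq2$. At the modified points, $\theta^{k-2}$ is nonzero on the fibre, because $\theta^{k-2}(z-\theta)\notin zB$. Elsewhere it has rank at least two. Hence $\theta^{k-2}s$ vanishes nowhere when $F\otimes L^{-1}$ is globally generated and $s$ is general.

(2) Let $k$ be the number of parts of $\beta^\rb$; we may assume $k>0$. Take $T=\bigoplus_aJ_{\nu_a}(\mathcal O_{x_a})$ of type $\beta^\rt$, where the $x_a$ are distinct points at which $\theta_V^{k-1}\neq0$. Complete $\theta_V\oplus\theta_T$ by a general map $V\to T\otimes K$. Then $\theta^k$ has image $T\otimes K^k$. Thus $\kappa_i=\kappa_i(V)$ for $i\leq k$, and $\kappa_{k+i}=[V]+\kappa_i(T)$.
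\end{proof}

\subsection{From vector bundles to coherent sheaves}
The next proof adapts the contraction argument used for Harder--Narasimhan strata in \cite{AGKRRV}.

\begin{lemma}\label{buntocoh}
If the singular support of a complex on $\Bun_\alpha$ is nilpotent of generic order $\leq k$, then the same holds for its extension by zero $\sK$ to $\Coh_\alpha$.
\end{lemma}

\begin{proof}
We consider points $(F,\theta)\in SS(\sK)$ and use induction on the length $t>0$ of the torsion of $F$. The extensions $0\to V\to F\to T\to0$, with $V$ locally free and $T\in\Tor_t$, form a vector bundle $\mathbb V$ over $\Tor_t\times\Bun$. The map $p:\mathbb V\to\Coh_\alpha$ is smooth because $\Ext^1(V,T)=0$. The torsion of $F$ has length $t$ on the zero section and smaller length elsewhere.

The complex $p^*\sK$ is equivariant for dilations and is extended by zero across the zero section. It is therefore the direct image of a complex on the blow-up of the zero section, which is pulled back from $\mathbb P(\mathbb V)$ outside the exceptional divisor and vanishes on that divisor. Let $(V\oplus T,\theta)\in SS(\sK)$, and let $(\theta_T,\theta_V)$ be the diagonal part of $\theta$, that is, the restriction of this covector to the zero section. By the estimate for proper direct images, the pull-back of $(\theta_T,\theta_V)$ lies in $SS(p^*\sK)$ at some nonzero point of $\mathbb V$. So $SS(\sK)$ contains an extension of $(T,\theta_T)$ by $(V,\theta_V)$ with smaller torsion. By induction, $\theta_T$ is nilpotent and $\theta_V^k=0$.
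\end{proof}

\section{Perverse sheaves on the stack of torsion sheaves}\label{torsion}

\subsection{Polynomial functors}
For a Riemann surface $Y$, let $\mathcal P_d(Y)$ be the category of perverse sheaves with nilpotent singular support on the stack of torsion sheaves of length $d$ on $Y$. For $Y=\C$ this stack is $\mathfrak{gl}_d/\GL_d$. A nilpotent matrix $\theta$ commuting with $x$ satisfies $\operatorname{tr}(x\theta)=0$, so our sheaves are locally constant along dilations. Therefore restriction from $\C$ to the unit disc is an equivalence. Moreover, the Fourier--Sato transform identifies $\mathcal P_d(\C)$ with the category of equivariant perverse sheaves on the nilpotent cone of $\mathfrak{gl}_d$. It commutes with induction, which is exact \cite{AHJR16}.

By Mautner's theorem \cite{Mau14}, the last category is equivalent to that of strict polynomial functors of degree $d$ over $\kk$. The intersection complex of the orbit of Jordan type $\lambda$ corresponds to the simple functor $\mathrm V(\lambda)$ of highest weight $\lambda$. The sheaf $\kk^{*d}\in\mathcal P_d(\C)$ corresponds to $U\mapsto U^{\otimes d}$. Its action of $\mathfrak S_d$ corresponds to the permutation action twisted by the sign \cite{AHJR14}.

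We globalize this as follows. Let $E=(E_1,\dots,E_a)$ be local systems on $Y$, and fix $N>d$. Polynomial functors of total degree $d$ in variables $U_1,\dots,U_a$ have the projective generator $\Gamma=((\bigoplus_iU_i\otimes\kk^N)^{\otimes d})^{\mathfrak S_d}$, with endomorphism algebra $S=((\mathrm{Mat}_N^{\,a})^{\otimes d})^{\mathfrak S_d}$. By smallness, $(\bigoplus_iE_i\otimes\kk^N)^{*d}$ is an intermediate extension from the locus of $d$ distinct points. So it carries commuting actions of $S$ and $\mathfrak S_d$, and we twist the latter by the sign. Let $\Gamma[E]$ be its invariant subobject. For a polynomial functor $P$ of degree $d$, put
\[
P[E]=\Gamma[E]\otimes_S\Hom(\Gamma,P)\in\mathcal P_d(Y).
\]

If $Y$ is a disjoint union of discs $\mathbb D_b$, then $\mathcal P_d(Y)$ is the category of polynomial functors of degree $d$ with one variable $U'_b$ for each disc, and
\begin{equation}\label{substitution}
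P[E]\quad\text{corresponds to}\quad P\Big(\big(\textstyle\bigoplus_bE_i(\mathbb D_b)\otimes U'_b\big)_i\Big).
\end{equation}
Indeed, this holds for tensor powers, compatibly with $S$ and $\mathfrak S_d$, and substitution is exact. In particular $P\mapsto P[E]$ is exact on any $Y$. The same reasoning gives $P[E]*P'[E]\simeq(P\otimes P')[E]$.

For one local system $E$, put $\sL_E^d=\bigwedge^d[E]$. As $\bigwedge^d$ is the image of the antisymmetrizer, $\sL^d_E$ is the intermediate extension of the symmetric power $E^{(d)}$. This is Laumon's sheaf \cite{Lau87}.

\subsection{The simple objects}
Let $\m=\m^\rt$ be a multisegment involving the distinct local systems $E=(E_1,\dots,E_a)$. We put
\[
\sS(\m)=\Big(\mathrm V(\m_{E_1,0}^\top)\boxtimes\dots\boxtimes\mathrm V(\m_{E_a,0}^\top)\Big)[E].
\]
In particular $\sS(E,0,d)=\sL_E^d$.

\begin{proposition}\label{rankzero}
Theorem \ref{mainbij} holds in rank zero.
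\end{proposition}

\begin{proof}
Let $\sT\in\mathcal P_d(X)$. Restrict it to $N$ disjoint discs and evaluate the resulting functor at $U'_b=\kk$. This gives a vector space $\omega(\sT)=\bigoplus_\nu\omega_\nu(\sT)$, graded by multidegrees. As the discs move, these spaces form a local system on the space of $N$ distinct points of $X$. This local system extends to $X^N$, by \eqref{substitution} applied inside larger discs. When all the discs lie in one disc, $\omega(\sT)$ is the value of a polynomial functor on $\kk^N$. Thus $\omega$ is an exact faithful functor on which $\GL_N(\kk)$ and $\pi_1(X)^N$ act.

\emph{Simplicity.} On $\omega(P[E])=P((E_{i,x}\otimes\kk^N)_i)$, both groups act through $\prod_i\GL(E_{i,x}\otimes\kk^N)$. The algebra $\kk[\pi_1(X)]$ surjects onto $\prod_i\End(E_{i,x})$. So the conjugates of elementary matrices under $\pi_1(X)^N$ generate $\prod_i\SL(E_{i,x}\otimes\kk^N)$. Since $N>d$, distinct simple functors give distinct irreducible representations of this group. Hence the $\sS(\m)$ are simple and pairwise non-isomorphic.

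\emph{Exhaustion.} Let $\sT$ be simple. Choose $\nu=(\nu_1,\dots,\nu_p,0,\dots,0)$ with all $\nu_b>0$, such that $\omega_\nu(\sT)\neq0$ and $p$ is maximal. Then $\sT$ vanishes on sheaves supported at more than $p$ points. Its restriction to $p$ discs in multidegree $\nu$ is a functor all of whose weights have one nonzero entry in each variable. Steinberg's tensor product theorem and the absence of self-extensions show that this functor is $\omega_\nu(\sT)\otimes\bigotimes_b(U'_b)^{(j_b)}$. Here $(j_b)$ denotes an iterated Frobenius twist, and $j_b=0$ if $\ell=0$.

The local system $\omega_\nu(\sT)$ on $X^p$ has an irreducible subobject. As $\kk$ is perfect, we can write it as the exterior product of the $j_b$-th Frobenius twists of irreducible local systems $E_b$. Let $\sT_b=U^{(j_b)}[E_b]$. The direct sum map is \'etale on tuples of sheaves with disjoint supports, and on that locus $\sT_1\boxtimes\dots\boxtimes\sT_p$ embeds in the pull-back of $\sT$. By adjunction, we obtain a nonzero map $\sT_1*\dots*\sT_p\to\sT$ over the open substack of sheaves supported at $p$ points or more. So $\sT$ is a constituent of some $P[E]$, and it is one of the $\sS(\m)$.

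\emph{Properties (1) and (2).} On a disc, $\sS(\m)$ is the functor $U\mapsto\bigotimes_i\mathrm V(\m_{E_i,0}^\top)(E_{i,x}\otimes U)$. It has a greatest weight, obtained by adding up the entries of each $\m_{E_i,0}^\top$ in consecutive groups of $m_{E_i}$ and summing over $i$. This weight is the transpose of the partition $\beta(\m)$. The Fourier transform is therefore supported on the closure of the orbit of type $\beta(\m)^\top$, and is nonzero on that orbit. This gives (1). Finally, $\bigotimes_j\bigwedge^{\mu_j}$ contains $\mathrm V(\mu^\top)$ once, and its other composition factors are $\mathrm V(\lambda^\top)$ with $\lambda$ dominating $\mu$. Together with Lemma \ref{extension}, this gives (2).
\end{proof}

\section{Derivatives of perverse sheaves}\label{derivatives}

\subsection{Laumon's Fourier transforms}
Let $\E_L$ be the stack of pairs $(F,s:L\to F)$, and let $j:\E_L^\circ\to\E_L$ be the open substack where $s$ is injective. We write $\pi$ for the maps that forget $s$, and $\iota:\Coh\to\E_L$ for the zero section. Over the open substack
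\[
\mathfrak U_L=\{F\mid\Ext^1(L,F)=0\},
\]
the stack $\E_L^\circ$ is open in a vector bundle.

The map $q:(F,s)\mapsto F_1=F/s(L)$ makes $\E^\circ_L$ a vector bundle stack over $\Coh$, with fibres $\Ext^1(F_1,L)/\Hom(F_1,L)$. So $\E^\circ_L$ is smooth. Its tangent space at $(F,s)$ is $\Ext^1(F_1,F)$, and a covector is a map $\eta:F\to F_1\otimes K$.

Locally on $\Coh$, represent $R\Hom(L_1,F_1)$ by a map of vector bundles $V^0\to V^1$. Its kernel is $\E_{L_1}$, and Serre duality gives $\E_L^\circ=(V^0)^*/(V^1)^*$. Scalar automorphisms of $F_1$ act by dilations, so all complexes on these stacks are conic. The Fourier--Sato transform gives a perverse exact equivalence
\[
\Phi:D(\E_L^\circ)\longrightarrow D(\E_{L_1}),\qquad\text{with }\Phi q^*=\iota_*.
\]
For a covector $(F,s,\eta)$, put $s_1=\eta s:L_1\to F_1$. If $s_1$ is injective with cokernel $F_2$, then $\eta$ induces $\eta_1:F_1\to F_2\otimes K$.

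\begin{lemma}\label{fourier}
The support of $\Phi\sK$ is the image of $SS(\sK)$ under $(F,s,\eta)\mapsto(F_1,s_1)$. If $s_1$ is injective, then $(F,s,\eta)\in SS(\sK)$ if and only if $(F_1,s_1,\eta_1)\in SS(j^*\Phi\sK)$. All points of $SS(j^*\Phi\sK)$ arise in this way, and the correspondence preserves irreducible components and their multiplicities.
\end{lemma}

\begin{proof}
The Fourier--Sato transform preserves singular supports and characteristic cycles under the canonical isomorphism $T^*(V^0)^*\simeq T^*V^0$ \cite[Theorem 5.5.5, Exercise IX.7]{KS90}. Signs do not matter, by conicity. A covector at $e$ corresponds to a covector at $u$ when together they form the differential of the pairing at $(e,u)$. So $u$ is the vertical part of $\eta$, which is $s_1$.

It remains to identify the restriction of the second covector to $\E_{L_1}^\circ$. A tangent vector $\delta\in\Ext^1(F_2,F_1)$ lifts to $\tilde\delta\in\Ext^1(F_2,F)$. This lift deforms $F$ without deforming the extension $\ker(F\to F_2)$ of $L_1$ by $L$. The class of that extension in $H^1(K)$ is $\langle e,s_1\rangle$, so the pairing is constant along the deformation. The value of the second covector on $\delta$ is therefore $\pm\langle\eta,\tilde\delta\rangle=\pm\langle\eta_1,\delta\rangle$.
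\end{proof}

Put $\Phi_k=\Phi(j^*\Phi)^{k-1}$ and $\Psi_k=(\Phi^{-1}j_!)^{k-1}\Phi^{-1}$. The functor $\Phi_k$ is composed of equivalences and restrictions to open substacks. So for each simple perverse sheaf $\sG$ on $\Coh$, there is a unique simple perverse sheaf $\sG^\uparrow$ on $\E_L^\circ$ with $\Phi_k\sG^\uparrow=\iota_*\sG$, and
\begin{equation}\label{lift}
[\sK:\sG^\uparrow]=[\Phi_k\sK:\iota_*\sG].
\end{equation}

Let $\Omega_k\subset T^*\E_L^\circ$ be the open set where the successive sections $s,s_1,\dots,s_{k-1}$ are injective. Equivalently, $s,\theta s,\dots,\theta^{k-1}s$ are independent at a general point of $X$, for any local lift $\theta$ of $\eta$. By Lemma \ref{fourier}, $\Phi_k\sK$ vanishes if and only if $SS(\sK)\cap\Omega_k$ is empty. It has the form $\iota_*\sG$ if and only if $s_k=0$ on $SS(\sK)\cap\Omega_k$. In that case, a point of $\Omega_k$ with $s_k=0$ lies in $SS(\sK)$ exactly when the induced Higgs field on $F_k$ lies in $SS(\sG)$. All of $SS(\sG)$ is obtained in this way, with matching components and multiplicities.

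Exact sequences $0\to A\to F\to Q\to0$ define four functors on these stacks. We describe them by their stalks, writing $\bar s$ for the image of $s$ in $Q$ and $\int$ for a direct image with compact supports:
\begin{align*}
(\sK\star\sG)(F,s)&=\int_{A\subset F}\sK(Q,\bar s)\otimes\sG(A),&
(\mathrm R\sK)(Q,\bar s;A)&=\int_{F,s}\sK(F,s),\\
(\sF\star'\sK)(F,s)&=\int_{s(L)\subset A\subset F}\sF(Q)\otimes\sK(A,s),&
(\mathrm R'\sK)(Q;A,s)&=\int_F\sK(F,s).
\end{align*}
We use $\mathrm R$ only for torsion sheaves $A$. On the targets of $\mathrm R$ and $\mathrm R'$, the factor without a section is treated as a parameter. By base change,
\[
\pi^*(\sF*\sG)=\pi^*\sF\star\sG,\qquad\iota_*\sF\star\sG=\sF\star'\pi^*\sG,\qquad\sF\star'\iota_*\sG=\iota_*(\sF*\sG).
\]
Likewise $\mathrm R\pi^*=\pi^*\Res$ and $\mathrm R\iota_*=\iota_*\Res$, and the same holds for $\mathrm R'$. The functors $\sF\star'-$, $\mathrm R$ and $\mathrm R'$ commute with $j^*$ and $j_!$. The complex $j_!\sK\star\sG$ vanishes outside $\E_L^\circ$.

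\begin{lemma}\label{commutation}
We have $\Phi j^*(j_!\sK\star\sG)\simeq\Phi\sK\star\sG$, and $\Phi$ commutes with $\sF\star'-$, $\mathrm R$ and $\mathrm R'$.
\end{lemma}

\begin{proof}
Over the stack of exact sequences $0\to A_1\to F_1\to Q_1\to0$, consider the linear maps of vector bundle stacks
\[
R\Hom(Q_1,L)[1]\xrightarrow{\ u\ }R\Hom(F_1,L)[1]\xrightarrow{\ v\ }R\Hom(A_1,L)[1].
\]
On injective pairs, the functors $-\star\sG$, $\sF\star'-$, $\mathrm R$, $\mathrm R'$ are given by $u_!$, $v^*$, $u^*$, $v_!$ respectively, combined with inverse images, direct images and tensor products on the base. The Fourier transform commutes with the operations on the base. It exchanges the direct image by a linear map with the inverse image by its transpose \cite[\S3.7]{KS90}. The transposes are $\Hom(L_1,A_1)\to\Hom(L_1,F_1)\to\Hom(L_1,Q_1)$, and they give back the four functors on $\E_{L_1}$.
\end{proof}

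\subsection{A microlocal estimate}
The Fourier transforms involve very unstable sheaves, at which $\pi$ is characteristic for the nilpotent cone. The next lemma shows that this does no harm on $\Omega_k$.

\begin{lemma}\label{limit}
Let $\sG$ be a complex on $\Coh$ whose singular support is nilpotent of generic order $\leq k$.
\begin{enumerate}
\item If $\sR$ is supported on $\E_L\setminus\E_L^\circ$, then $SS(j^*(\sR\star\sG))$ does not meet $\Omega_{k+1}$.
\item If $(F,s,\eta)\in SS(\pi^*\sG)\cap\Omega_k$, then $\eta$ lifts to a Higgs field $\theta$ with $(F,\theta)\in SS(\sG)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is local on $\E_L^\circ$, so it involves only a part of $\E_L$ of finite type. By equivariant resolution of singularities and induction on the support, we may assume that $\sR$ is the direct image of a complex $\sR'$ under a proper representable map $Z\to\E_L\setminus\E_L^\circ$, with $Z$ smooth. For (2), we take for $Z$ the point $(Q,\bar s)=(0,0)$, with $\sR'=\kk$.

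Let $\mathfrak Y$ classify a point of $Z$ with image $(Q,\bar s)$, an exact sequence $0\to A\to F\to Q\to0$, and an injective lift $s$ of $\bar s$. Let $h$, $a$, $p$ send these data to the point of $Z$, to $A$, and to $(F,s)$. The map $p$ is proper, and the complex under study is $p_*(h,a)^*(\sR'\boxtimes\sG)$. The relative tangent complex of $h$ is $R\Hom(F_1,A)[1]$. Since $\Ext^2$ vanishes on $X$, the map $h$ is smooth, and so is $\mathfrak Y$.

Let $(F,s,\eta)$ be in the singular support. Then $p^*\eta$ lies in the singular support of $(h,a)^*(\sR'\boxtimes\sG)$ at some point $y$. Choose compatible smooth charts and local coordinates. By \cite[Proposition 6.2.4, Corollary 6.4.4]{KS90}, there are points $y_n\to y$, covectors $\nu_n$ on $Z$, and points $(A_n,\theta_n)\in SS(\sG)$ with $A_n\to a(y)$, such that
\begin{equation}\label{sequence}
{}^tdh_{y_n}(\nu_n)+{}^tda_{y_n}(\theta_n)\longrightarrow p^*\eta,\qquad|A_n-a(y_n)|\cdot|\theta_n|\longrightarrow0.
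\end{equation}

Let $x\in X$ be a point where $F_1$ and $Q$ are locally free, with local coordinate $z$. The section $s$ gives a nonzero vector $v$ in the fibre $A_x$. At $y_n$ it gives vectors $v_n\to v$. For $B\in\Hom(F_x/v,A_x)$, the polar part $B/z$ defines a class in $\Ext^1(F_1,A)$. In families, these classes are vector fields near $y$ that are killed by $dh$. The image of such a vector under $dp$ pairs with $\eta$ to give $\operatorname{tr}(B\eta(x))$. Its image under $da$ is the vector defined in the same way by $B|_{A_x}$, which pairs with a Higgs field $\theta$ on $A$ to give $\operatorname{tr}(B\theta(x))$.

Lift these vector fields compatibly to the charts and evaluate \eqref{sequence} on them. The second limit allows us to evaluate at $A_n$ instead of $a(y_n)$. We find that
\begin{equation}\label{fibre}
\eta(x)(A_x)\subset A_x/v\qquad\text{and}\qquad\theta_n(x)\bmod v_n\longrightarrow\eta(x)|_{A_x}.
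\end{equation}
We have $\theta_n(x)^k=0$. The independence of $v,\theta v,\dots,\theta^kv$ is an open condition on the pair $(v,\theta\bmod v)$. So \eqref{fibre} proves (1).

In case (2) we have $A=F$, and we take $x$ general. Write $\theta_n(x)=u_n+v_n\otimes\varphi_n$, where $u_n$ converges to a lift of $\eta(x)$. Since $\eta\in\Omega_k$, there is a convergent sequence of linear forms $\lambda_n$ with $\lambda_n(u_n^iv_n)=\delta_{i,k-1}$ for $0\leq i<k$. Applying $\lambda_n$ to
\[
0=\theta_n(x)^k=u_n^k+\sum_{i=0}^{k-1}u_n^i\,(v_n\otimes\varphi_n)\,\theta_n(x)^{k-1-i}
\]
gives $\varphi_n=-\lambda_nu_n^k$. Hence $\theta_n(x)$ is bounded, for all but finitely many $x$.

Suppose that the covectors $\theta_n$ are unbounded. A subsequence of $\theta_n/|\theta_n|$ then converges to a nonzero Higgs field on $F$ which vanishes at almost all points. By \eqref{sequence}, it takes values in the line bundle $s(L)\otimes K$. This is a contradiction. So a subsequence of $\theta_n$ converges, and its limit is the required lift.
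\end{proof}

\begin{proposition}\label{leibniz}
\begin{enumerate}
\item If $SS(\sK)\subset\sN_{\leq k}$, then $\Phi_k\pi^*\sK=\iota_*D^k_L\sK$ for a complex $D^k_L\sK$ on $\Coh$. Every point of $SS(D_L^k\sK)$ is a quotient, as in Lemma \ref{quotient}, of a point of $SS(\sK)$.
\item If $SS(\sF)\subset\sN_{\leq a}$ and $SS(\sG)\subset\sN_{\leq b}$, with $a,b\geq1$, then $D_L^{a+b}(\sF*\sG)\simeq D_L^a\sF*D^b_{L_a}\sG$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The Higgs field given by Lemma \ref{limit}(2) has generic order $k$. So $\theta^k=0$, and $s_k=0$.

(2) Let $\sF_0=\pi^*\sF$ on $\E_L$, and $\sF_{i+1}=\Phi j^*\sF_i$. For $i<a$, let $\sR_i$ be the cone of $j_!j^*\sF_i\to\sF_i$. By Lemma \ref{limit}(1), $\Phi_{a+b-i}$ kills $j^*(\sR_i\star\sG)$. Lemma \ref{commutation} then gives
\[
\Phi_{a+b-i}\,j^*(\sF_i\star\sG)\simeq\Phi_{a+b-i-1}\,j^*(\sF_{i+1}\star\sG).
\]
After $a$ steps we reach $\sF_a\star\sG=D_L^a\sF\star'\pi^*\sG$, and $\Phi_bj^*$ commutes with $\star'$.
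\end{proof}

\subsection{The highest derivative of a simple perverse sheaf}
We say that a simple perverse sheaf on a component of $\Coh$ of positive rank \emph{has order $k$} if its support meets $\Bun$, its singular support over $\Bun$ is nilpotent, and the largest nilpotency order occurring there is $k$. If $\beta=\beta^\rb$ has $k$ parts, let $\mathcal I_\beta$ be the set of simple sheaves of order $k$ whose singular support contains $\Lambda_\beta$. Every simple sheaf of order $k$ lies in some $\mathcal I_\beta$.

\begin{proposition}\label{highest}
Let $\beta=\beta^\rb$ have $k$ parts, and let $L\ll0$.
\begin{enumerate}
\item For $\sS\in\mathcal I_\beta$, there is a unique simple perverse sheaf $\partial_L\sS$ such that $\pi^*\sS\simeq(\partial_L\sS)^\uparrow$ over $\mathfrak U_L$. It determines $\sS$. We have $SS(\sS)\subset\sN_{\leq k}$, and the multiplicity of $\Lambda_\beta$ in $CC(\sS)$ is that of $\Lambda_{\beta^-}$ in $CC(\partial_L\sS)$.
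\item Let $SS(\sK)\subset\sN_{\leq k}$, and let $\sG$ be simple with $\Lambda_{\beta^-}\subset SS(\sG)$. Then $[D_L^k\sK:\sG]$ equals $[\sK:\sS]$ if $\sG=\partial_L\sS$ for some $\sS\in\mathcal I_\beta$, and is zero otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $(F,\theta,s)$ as in Lemma \ref{points}(1), with $F\in\mathfrak U_L$. Over $\mathfrak U_L$, the map $\pi$ is smooth and its nonempty fibres are connected. So $\pi^*$ is exact there, and sends distinct simple sheaves to distinct simple sheaves or to zero.

(1) Let $\sF_0$ be the simple sheaf on $\E^\circ_L$ which agrees with $\pi^*\sS$ over $\mathfrak U_L$. It is a constituent of $\pi^*\sS$, and our triple gives a point of $SS(\sF_0)\cap\Omega_k$. Let $\mathfrak O\subset\E^\circ_{L_{k-1}}$ be the open substack where the sheaf is locally free. By Lemmas \ref{fourier} and \ref{points}(1), the sheaf $\sF=(j^*\Phi)^{k-1}\sF_0$ is simple and nonzero on $\mathfrak O$.

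A point of $SS(\sF)$ over $\mathfrak O$ comes from a point of $SS(\pi^*\sS)\cap\Omega_k$ whose underlying sheaf is locally free. By Lemmas \ref{buntocoh} and \ref{limit}(2), this point lifts to a Higgs bundle in $SS(\sS)$. So $s_k=0$ at this point. By \cite[Proposition 5.4.5]{KS90}, $\sF$ is locally constant along the fibres of $q|_{\mathfrak O}$.

Consider a nonempty fibre, over a sheaf with torsion $T$. Up to contractible factors, it is the set of generators of the $\mathcal O$-module $\Ext^1(T,L_{k-1})$. The connected group of automorphisms of $T$ acts simply transitively on this set, and the restriction of $\sF$ is equivariant. So $\sF$ is constant on the fibre. Its generic local system therefore descends along $q$. As $q^*$ commutes with intermediate extensions, $\sF=q^*\sG$ for a simple sheaf $\sG$. Thus $\sF_0=\sG^\uparrow$, and we put $\partial_L\sS=\sG$.

Now let $(F',\theta')\in SS(\sS)$. By Lemma \ref{buntocoh}, it is nilpotent of generic order $\leq k$. If the generic order is $k$, apply the above with a line bundle that is also very negative with respect to $F'$. For a general section $s'$ we get $s'_k=0$. So $\theta'^ks'$ takes values in a locally free subsheaf. It vanishes generically, hence everywhere. Therefore $\theta'^k=0$, and $SS(\sS)\subset\sN_{\leq k}$.

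By \eqref{lift}, $\partial_L\sS$ is a constituent of $D^k_L\sS$, so its singular support is nilpotent. The assertion on multiplicities follows from Lemmas \ref{fourier} and \ref{quotient}.

(2) By the same two lemmas, $SS(\sG^\uparrow)$ contains the covectors given by all triples of type $\beta$ with $\theta^{k-1}s$ injective. In particular $\sG^\uparrow$ is nonzero over $\mathfrak U_L$. We may therefore compute $[D_L^k\sK:\sG]=[\pi^*\sK:\sG^\uparrow]$ over $\mathfrak U_L$. A constituent of $\sK$ whose pull-back is $\sG^\uparrow$ has $\Lambda_\beta$ in its singular support, so it belongs to $\mathcal I_\beta$.
\end{proof}

\section{Classification of the simple perverse sheaves}\label{classification}

We now define Speh sheaves, starting from $\sS(E,0,d)=\sL_E^d$. Let $r\geq1$, and let $\beta$ be the vector partition of the segment $(E,r,d)$. A \emph{Speh sheaf} $\sS(E,r,d)$ is an element of $\mathcal I_\beta$ such that
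\[
\partial_L\sS(E,r,d)=\sS(E,r-1,d-m_El)\qquad\text{for all }L\ll0.
\]
It is unique if it exists. Its singular support lies in $\sN_{\leq m_E}$, so it has types $\geq\beta$. By Lemma \ref{extension}, $\sM(\m)$ has types $\geq\beta(\m)$ whenever its factors exist.

\subsection{The leading component of the singular support}

\begin{lemma}\label{leading}
Assume Theorem \ref{mainbij} in ranks $<n$. Let $\sS$ be a simple sheaf of order $k$ in rank $n$. There is a unique $\beta$ such that $\sS\in\mathcal I_\beta$ and such that, for each $L\ll0$, we have $\partial_L\sS=\sS(\m^-)$ for some $\m$ with $\beta(\m)=\beta$. No point of $SS(\sS)$ has a type whose partition of ranks is strictly dominated by that of $\beta$. Every component $\Lambda_\gamma\subset SS(\sS)$ with the same ranks as $\beta$ satisfies $\beta\preceq\gamma$.
\end{lemma}

\begin{proof}
Among the partitions of ranks of the points of $SS(\sS)$ of generic order $k$, choose a minimal one $\rho$. It is then minimal among those of all points of $SS(\sS)$. Let $\Sigma$ be the nonempty set of types of components of $SS(\sS)$ with ranks $\rho$. These types have exactly $k$ parts, since $SS(\sS)\subset\sN_{\leq k}$.

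Let $\gamma\in\Sigma$ and $L\ll0$, and write $\partial_L\sS=\sS(\n)$. Then $\beta(\n)\preceq\gamma^-$. By Proposition \ref{leibniz}(1), $\beta(\n)=\beta_L^-$, where $\beta_L$ is the type of a point of $SS(\sS)$ of generic order $k$. By minimality, $\beta_L$ has ranks $\rho$, and $\beta_L\preceq\gamma$.

We can apply this to two elements of $\Sigma$ with the same $L$. So all elements of $\Sigma$ have the same partial sums at the indices where $\rho$ drops. Only finitely many such vector partitions lie below a given one. Hence $\Sigma$ has a minimal element $\beta$. Take $L\ll0$ with respect to $\beta$. The point of type $\beta_L$ lies on a component whose type belongs to $\Sigma$ and is $\leq\beta_L\leq\beta$. Thus $\beta_L=\beta$, and it follows that $\beta\preceq\gamma$ for all $\gamma\in\Sigma$.

Finally, $\beta(\n)=\beta^-$ has $k$ parts, none equal to $(0,1)$. So each segment $(E,r,d)$ of $\n$ contributes exactly $m_E$ parts, and $\n=\m^-$ with $\beta(\m)=\beta$.
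\end{proof}

We call $\beta$ the \emph{leading type} of $\sS$.

\subsection{The induction on the rank}
Let $\mathfrak Z_t\subset\Coh$ be the smooth locally closed substack of sheaves whose torsion has length $t$. The map $V\oplus T\mapsto(V,T)$ makes it a gerbe over $\Bun\times\Tor_t$ for the vector group $\Hom(V,T)$. We identify complexes on these two stacks.

\begin{proposition}\label{induction}
Assume that $\sS(E,r,d)$ exists whenever $m_Er\leq n$. Then Theorem \ref{mainbij} holds in ranks $\leq n$. The bijection is determined by Section \ref{torsion} and the following two rules.
\begin{enumerate}
\item[(a)] If $\m=\m^\rb$, then $\partial_L\sS(\m)=\sS(\m^-)$ for all $L\ll0$.
\item[(b)] In general, $\sS(\m)$ is the intermediate extension of $\sS(\m^\rb)|_{\Bun}\boxtimes\sS(\m^\rt)$ from $\mathfrak Z_t$, where $(0,t)$ is the class of $\m^\rt$.
\end{enumerate}
\end{proposition}

\begin{proof}
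By Proposition \ref{rankzero} and induction, we may assume the result in ranks $<n$, with $n>0$.

\emph{Sheaves whose support meets $\Bun$.} Fix $\beta=\beta^\rb$ of rank $n$ with $k$ parts, and $L\ll0$. By Lemma \ref{leading}, $\partial_L$ embeds the set of simple sheaves of leading type $\beta$ in the set of multisegments $\m$ with $\beta(\m)=\beta$.

Let $\m$ be such a multisegment, and apply Proposition \ref{leibniz}(2) to \eqref{standard}. The $i$-th factor is replaced by its derivative of order $m_i$ with respect to $L_{m_1+\dots+m_{i-1}}$. By Proposition \ref{highest}(2), this derivative contains exactly once the Speh sheaf of the segment
\[
\Big(E_i,\ r_i-1,\ c_i-m_il-(g-1)m_i\Big(\sum_{j>i}m_j-\sum_{j<i}m_j\Big)\Big),
\]
which is the $i$-th factor of $\sM(\m^-)$. Its other constituents satisfy $\theta^{m_i}=0$ on their singular supports, which do not contain the component attached to that segment. So all their types are strictly larger. By Lemma \ref{extension}, they contribute no constituent whose singular support contains $\Lambda_{\beta^-}$. Hence
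\begin{equation}\label{compare}
[D^k_L\sM(\m):\sS(\m'^-)]=[\sM(\m^-):\sS(\m'^-)]\qquad\text{whenever }\beta(\m')=\beta.
\end{equation}

For $\m'=\m$, the right side is $1$. By Proposition \ref{highest}(2), $\sM(\m)$ has a constituent $\sS_L(\m)\in\mathcal I_\beta$ with derivative $\sS(\m^-)$. It has types $\geq\beta$, so its leading type is $\beta$. Thus $\m\mapsto\sS_L(\m)$ is a bijection onto the simple sheaves of leading type $\beta$.

By \eqref{compare}, the matrix $[\sM(\m):\sS_L(\m')]$ is unitriangular for $\trianglelefteq$. Only finitely many $\m'\trianglerighteq\m$ satisfy $\beta(\m')=\beta$. Descending induction now shows that $\sS_L(\m)$ does not depend on $L$, and we call it $\sS(\m)$. Property (1) of the theorem follows from Lemma \ref{leading} and the bound on types.

\emph{The general case.} Let $\sS$ be simple with nilpotent singular support, and let $t$ be the generic length of the torsion on its support. Then $\sS$ is the intermediate extension of a simple sheaf on $\mathfrak Z_t$. On $\Bun\times\Tor_t$, the singular support of this sheaf is a union of products of components of the two nilpotent cones. So it is a local system on a dense open part of its support which is a product. This local system is irreducible, hence an exterior product. Therefore $\sS$ is given by rule (b) for a unique $\m$.

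Conversely, $\sM(\m)=\sM(\m^\rb)*\sM(\m^\rt)$ vanishes where the torsion has length $<t$. Its restriction to $\mathfrak Z_t$ is $\sM(\m^\rb)|_{\Bun}\boxtimes\sM(\m^\rt)$. This gives the multiplicities in property (2) when $\beta(\m')=\beta(\m)$. It also shows that the sheaf $\sS(\m)$ of rule (b) has types $\geq\beta(\m)$. By Lemma \ref{points}(2), its singular support contains a point of type $\beta(\m)$, hence contains $\Lambda_{\beta(\m)}$. The rest of property (2) follows, because $\sM(\m)$ has types $\geq\beta(\m)$.

Finally, let $\Lambda_\gamma\subset SS(\sS(\m))$ have the same ranks as $\beta(\m)$. Since $\gamma\geq\beta(\m)$, the total degree of $\gamma^\rt$ is at most $t$. The points given by Lemma \ref{points}(2) lie over the support, so this degree equals $t$. They also show that $\Lambda_{\gamma^\rb}\subset SS(\sS(\m^\rb))$. Hence $\beta(\m)\preceq\gamma$.
\end{proof}

\section{Existence of the Speh sheaves}\label{speh}

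Until Section \ref{modular}, we take $\kk=\C$ and fix an irreducible local system $E$ of rank $m$.

\subsection{The category generated by a cuspidal sheaf}
We use the following known results. They are elementary for $m=1$.

\begin{theorem}[\cite{FGV02,Gai04,AGKRRV}]\label{fgv}
The perverse sheaves $\Aut^d_E$ are simple, and they satisfy the following.
\begin{enumerate}
\item Over any open substack of finite type of $\Coh_{(m,d)}$, we have $\pi^*\Aut_E^d\simeq\Psi_m\iota_*\sL_E^{d-ml}$ for $L\ll0$.
\item On $\Bun$, we have $\sL_E^t*\Aut_E^d\simeq\Aut_E^{d+t}\otimes\operatorname{Sym}^tH^*(X,E\otimes E^\vee)$.
\item The singular support of $\Aut_E^d$ on $\Bun$ is nilpotent.
\end{enumerate}
\end{theorem}

For $L=K^{m-1}$ and large $d$, assertion (1) is the irreducibility and descent of Laumon's complex \cite[\S\S3--6]{FGV02}, which rest on the vanishing theorem of \cite{Gai04}. The general case follows by twisting with line bundles, using the eigenproperty for the top Hecke functor. Assertion (2) is the action of the averaging functor on an eigensheaf \cite[\S9]{FGV02}. Assertion (3) is in \cite[\S14.4]{AGKRRV}. For complex curves the first two references use $D$-modules. Their Fourier transforms correspond to ours because all objects are monodromic \cite{Bry86}.

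Let $\mathcal C_E$ be the class of complexes all of whose constituents occur in induction products of sheaves $\Aut_E^d$ and $\sL_E^1$. The decomposition theorem for semisimple coefficients (see \cite{dC16}) shows that these constituents are direct summands, on every open substack of finite type. So $\mathcal C_E$ is stable under induction. It contains the sheaves $\sL_E^d$.

\begin{lemma}\label{stable}
Let $\sK\in\mathcal C_E$. The constituents of $\Res\sK$ are exterior products of objects of $\mathcal C_E$. If $SS(\sK)\subset\sN_{\leq k}$, then $D^k_L\sK\in\mathcal C_E$.
\end{lemma}

\begin{proof}
We have $\Res\sL_E=\sL_E\boxtimes\sL_E$ \cite{Lau87}. Apply $\mathrm R$ and $\mathrm R'$ to Theorem \ref{fgv}(1), and use Lemma \ref{commutation}. We find that $\Res\Aut_E$ is $\Aut_E\boxtimes\sL_E$ when the subsheaf is torsion, is $\sL_E\boxtimes\Aut_E$ when the quotient is torsion, and is zero otherwise.

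The complex $\Res(\sF*\sG)$ is computed on the stack of sheaves with two subsheaves. Stratify this stack by the class of the intersection. Each stratum classifies exact $3\times3$ diagrams. Because $\Ext^2=0$, it is a torsor under a vector bundle stack over the stack of the outer edges of such diagrams. So $\Res(\sF*\sG)$ has a locally finite filtration whose terms are inductions, in both variables, of components of $\Res\sF$ and $\Res\sG$; this is the usual geometric form of Green's formula. The first assertion follows for induction products of the generators. It then follows for their summands, and so for all of $\mathcal C_E$.

For the second assertion, restrict the isomorphism $\mathrm R'\Phi_k\pi^*\sK\simeq\Phi_k\pi^*\Res\sK$ to the component where the subsheaf is zero. The left side becomes $D_L^k\sK$. On the right side, a constituent $\sS_1\boxtimes\sS_2$ of $\Res\sK$ contributes the tensor product of $\sS_1$ with a complex of vector spaces.
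\end{proof}

\begin{lemma}\label{onlyE}
Assume that all Speh sheaves exist in ranks $<n$. Let $\sS\in\mathcal C_E$ be simple of order $k$ in rank $n$. Then the multisegments attached to $\sS$ by Lemma \ref{leading} involve only $E$, so $m$ divides $k$. If $k=m$, then $\sS$ is a Speh sheaf $\sS(E,r,d)$.
\end{lemma}

\begin{proof}
Restriction to $\mathfrak Z_t$ is a component of $\Res$. By Lemma \ref{stable}, rules (a) and (b) therefore preserve $\mathcal C_E$. In rank zero, the simple objects of $\mathcal C_E$ have the form $P[E]$. By induction, a sheaf $\sS(\n)\in\mathcal C_E$ of rank $<n$ involves only $E$. We apply this to $\partial_L\sS$.
\end{proof}

\subsection{Speh sheaves with complex coefficients}

\begin{proposition}\label{complexspeh}
All Speh sheaves $\sS(E,r,d)$ exist and belong to $\mathcal C_E$. For $r\geq1$,
\begin{equation}\label{hecke}
\sS(E,r,d)|_{\mathfrak Z_t}\simeq\sS(E,r,d-t)|_{\Bun}\boxtimes\sL_E^t.
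\end{equation}
\end{proposition}

\begin{proof}
We use induction on $n=mr$, for all $E$ at once. For $r=1$, Lemma \ref{onlyE} shows that $\Aut_E^d$ is a Speh sheaf. Let $r\geq2$ and $\delta=(g-1)m^2$. For $c\ll0$, consider
\[
\mathscr I=\sS(E,r-1,d-c+\delta)*\Aut_E^{c-\delta}.
\]
This is the standard complex of $\m_0=\{(E,r-1,d-c),(E,1,c)\}$.

\emph{Step 1: $\mathscr I$ is nonzero at a bundle that does not depend on $c$.} Let $F'$ and $F''$ be general points of the supports of $\sS(E,r-1,d)$ and $\Aut_E^0$, and put $F_0=F'\oplus F''$. The stalk $\mathscr I_{F_0}$ is the cohomology of a complex on a Quot scheme of $F_0$. This complex is equivariant for the group $\mathbf G_m$ that scales $F'$. The subsheaves contained in $F''$ form an open and closed part of the fixed locus. By \eqref{hecke} for $r-1$, the equivariant cohomology of this part is
\[
H^*(B\mathbf G_m)\otimes\sS(E,r-1,d)_{F'}\otimes\big(\sL_E^{\delta-c}*\Aut_E^{c-\delta}\big)_{F''}.
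\]
By Theorem \ref{fgv}(2), this is a nonzero free module. The localization theorem \cite[Theorem 6.2]{GKM98} gives $\mathscr I_{F_0}\neq0$.

Let $\sS$ be a constituent of $\mathscr I$ whose support contains $F_0$. Its order is at most $2m$. By Lemma \ref{onlyE}, $\sS$ is the desired Speh sheaf unless its order is $2m$.

\emph{Step 2: the order of $\sS$ is not $2m$.} Suppose that it is. Let $\beta$ be the leading type of $\sS$, and let $\m$ be given by Lemma \ref{leading}. Then $\m$ consists of two segments for $E$, and $\beta\geq\beta(\m_0)$. As $c\ll0$, this forces
\[
\m=\{(E,r-1,e'),(E,1,e'')\},\qquad e'=\deg\beta_{\leq m}\geq d-c,\qquad e''=d-e'\leq c.
\]
Consider the product in the opposite order,
\[
\mathscr J=\Aut_E^{e''+\delta}*\sS(E,r-1,e'-\delta).
\]
It has types $\geq\beta$, by Lemma \ref{extension}.

Choose Higgs bundles $(Q,\theta_Q)$ and $(A,\theta_A)$ whose types are the leading types of its two factors. Up to twisting by line bundles, we can take them from a finite list independent of $c$. Then all Harder--Narasimhan slopes of $A$ are much larger than those of $Q$. So $A$ is the only subsheaf of its class in $A\oplus Q$, and $\Hom(A,Q)=0$. The map $p$ defining $\mathscr J$ is therefore a closed immersion near $A\oplus Q$. Consequently $SS(\mathscr J)$ contains all the Higgs fields
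\[
\theta=\begin{pmatrix}\theta_A&\varphi\\0&\theta_Q\end{pmatrix},\qquad\varphi\in\Hom(Q,A\otimes K).
\]
The bundle $Q^\vee\otimes A\otimes K$ is globally generated. For general $\varphi$, the Jordan blocks of $\theta$ at the generic point of $X$ thus have sizes $2m,m,\dots,m$, and $\ker\theta^m=A$. The type $\gamma$ of $\theta$ has the same ranks as $\beta$, and $\deg\gamma_{\leq m}=e'$ by \eqref{deftype}.

Let $\sS'$ be a constituent of $\mathscr J$ with this point in its singular support. It lies in $\mathcal C_E$ and has order $2m$. By Lemma \ref{leading}, its leading type satisfies $\beta\leq\beta'\leq\gamma$. So $\beta'_{\leq m}=\beta_{\leq m}$, and the multisegment of $\sS'$ is again $\m$. Since $\partial_L$ is injective, $\sS'=\sS$. Hence $F_0$ lies in the support of $\mathscr J$. It then has a quotient of rank $m$ and degree $e''+\delta\leq c+\delta$, which is impossible for $c\ll0$.

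\emph{Step 3: proof of \eqref{hecke} for $r\geq1$.} Write $\sS=\sS(E,r,d)$, and let $\Res$ denote the component with subsheaf in $\Tor_t$. By Lemma \ref{stable}, a constituent of $\Res\sS$ meeting $\Bun\times\Tor_t$ has the form $\sS'\boxtimes\sT$ with $\sS'\in\mathcal C_E$. For $k>m$ we have $\Phi_k\pi^*\Res\sS=\mathrm R\Phi_k\pi^*\sS=0$, by Lemma \ref{limit}(2). So $\sS'$ has order $m$, and $\sS'=\sS(E,r,d-t)$. By \eqref{lift} and Lemma \ref{commutation},
\[
[\Res\sS:\sS'\boxtimes\sT]=[\Res D_L^m\sS:\partial_L\sS'\boxtimes\sT]\qquad(L\ll0).
\]
The constituents of $D^m_L\sS$ lie in $\mathcal C_E$ and satisfy $\theta^m=0$, so each has a single segment. By Proposition \ref{highest}(2), $D_L^m\sS=\sS(E,r-1,d-ml)$. By induction, or by $\Res\sL_E=\sL_E\boxtimes\sL_E$ when $r=1$, the multiplicity is $1$ for $\sT=\sL_E^t$ and $0$ otherwise.
\end{proof}

\subsection{Speh sheaves with arbitrary coefficients}\label{modular}
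A sheaf $\sS$ is recovered from $\partial_L\sS$ by Fourier transforms, intermediate extensions, and descent along a smooth map with connected fibres. These operations commute with extensions of the field of coefficients, which also preserve singular supports. So the existence of $\sS(E,r,d)$ is insensitive to extensions of algebraically closed fields. In characteristic zero, any local system is defined over a countable algebraically closed field, which embeds in $\C$. Hence Proposition \ref{complexspeh} holds whenever $\ell=0$.

Now let $\ell>0$. Let $\mathbb O$ be the ring of Witt vectors of $\kk$, with fraction field $\mathbb K$. An irreducible local system $E$ is a point of $\GL_m^{2g}(\kk)$ at which the product of commutators $\GL_m^{2g}\to\SL_m$ takes the value $1$. The annihilator in $\mathfrak{gl}_m$ of the image of the differential of this map is $\End(E)=\kk$. So the map is smooth at this point. By Hensel's lemma, $E$ lifts to a local system $\tilde E$ over $\mathbb O$. It is irreducible over $\overline{\mathbb K}$.

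Call a simple perverse sheaf $\sS$ over $\overline{\mathbb K}$ \emph{integral} if its generic local system comes from a local system of free $\mathbb O$-modules. The intermediate extension of such a lattice is torsion-free, so its derived reduction $\overline\sS$ is perverse. The composition multiplicities of $\overline\sS$ do not depend on the lattice \cite{Jut09}. The sheaves $\sS$ and $\overline\sS$ have the same stalkwise Euler characteristics. They therefore have the same characteristic cycle and the same singular support.

If $\sS$ has order $k$ and $\partial_L\sS$ is integral, then the recovery procedure above shows that $\sS$ is integral. Reduction commutes with $\Phi_k$ and $\pi^*$. Let $\gamma=\gamma^\rb$ have $k$ parts, let $L\ll0$, and let $\sG$ be a simple sheaf over $\kk$ with $\Lambda_{\gamma^-}\subset SS(\sG)$. Computing the multiplicity of $\sG^\uparrow$ in the reduction of $(\partial_L\sS)^\uparrow$, as in Proposition \ref{highest}(2), gives
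\begin{equation}\label{reduction}
\big[\overline{\partial_L\sS}:\sG\big]=
\begin{cases}
[\overline\sS:\sS']&\text{if }\sG=\partial_L\sS'\text{ for some }\sS'\in\mathcal I_\gamma,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proposition}\label{allspeh}
All Speh sheaves exist over $\kk$.
\end{proposition}

\begin{proof}
Only the case $\ell>0$ remains. Let $\beta$ be the vector partition of $(E,r,d)$. We show by induction on $r$ that $\sS(\tilde E,r,d)$ is integral, that exactly one constituent of its reduction has $\Lambda_\beta$ in its singular support, and that this constituent is a Speh sheaf for $(E,r,d)$.

For $r=0$, the reduction of $\sL_{\tilde E}^d$ contains $\sL_E^d$. On a disc, both are sums of the same induction products of constant sheaves, at the level of Grothendieck groups, by \eqref{substitution}. So they are equal. For $r>0$, formula \eqref{reduction} shows that, for every $L\ll0$, the map $\partial_L$ matches the constituents in question with those of the reduction of $\sS(\tilde E,r-1,d-m_El)$. This completes the induction.
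\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Proof of Theorem \ref{mainbij}}
Combine Propositions \ref{induction} and \ref{allspeh}. \qed

\subsection{Proof of Theorem \ref{mainmult}}
We use Ringel duality for Schur algebras \cite[\S3]{Don93}. For partitions $\lambda,\mu$ with at most $p$ parts, it gives
\begin{equation}\label{ringel}
\dim\mathrm V(\lambda^\top)_{\mu^\top}=(\mathrm A(\mu):\mathrm T(\lambda)),\qquad
[\Delta(\lambda^\top):\mathrm V(\mu^\top)]=(\mathrm T(\mu):\Delta(\lambda)).
\end{equation}
The left sides concern polynomial functors, and the right sides concern $\GL_p$.

Suppose first that the rank is zero. For a polynomial functor $P$ in one variable, the multiplicity of $\Lambda_\gamma$ in $CC(P[\kk])$ is the dimension of the weight space $P_{\gamma^\top}$. For $\ell=0$, this is the Fourier transform of \cite[Theorem 0.2]{EM99}. In general, both sides are additive in $P$. The tensor products of exterior powers span the Grothendieck group, and for them both sides are independent of $\ell$. With \eqref{ringel}, this gives the formula in (1).

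In characteristic zero, $\sS(\tilde\m)$ is the intermediate extension of a local system built from the $\tilde E_i$ and Specht modules, so it is integral. Its class is an integral combination of classes of products of sheaves $\sL^d_{\tilde E_i}$. These reduce to the corresponding products of sheaves $\sL^d_{E_i}$. So its reduction has the same class as $(\boxtimes_i\Delta(\m_{E_i,0}^\top))[E]$, and \eqref{ringel} gives the formula in (2).

In positive rank, integrality follows from rules (a) and (b). The triangularity statements then follow from Theorem \ref{mainbij}(1), since reduction preserves singular supports. We prove the two formulas by induction on the rank.

Suppose that the vector partitions have no parts of rank zero. By Proposition \ref{highest} and \eqref{reduction}, the left sides are unchanged when we pass to $\beta^-,\gamma^-$ or to $\m^-,\m'^-$, for $L\ll0$. So are the right sides, because each weight is twisted by a power of the determinant. If $\m_{E,1}$ and $\m'_{E,1}$ have different lengths, they give partitions of different sizes, and the corresponding factor remains zero.

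In general, if the parts of rank zero have different total degrees, then both sides vanish. If both total degrees equal $t$, we restrict to the open substack where the torsion has length $\leq t$. By rule (b), the multiplicities there are products of those on $\Bun$ and on $\Tor_t$. For (1), we use that $\Lambda_{\gamma^\rb}\times\Lambda_{\gamma^\rt}$ corresponds to the component $\Lambda_\gamma$, by Lemmas \ref{extension} and \ref{points}(2). \qed

\subsection{Proof of Theorem \ref{mainchar}}
The sheaves $\Aut_E^d$ have nilpotent singular support, by Theorem \ref{fgv}(3), Lemma \ref{buntocoh} and Section \ref{modular}. Induction preserves this property. This proves one implication.

Conversely, let $\m$ be a multisegment. If $\ell=0$, then $\sS(\m)$ is a constituent of $\sM(\m)$. By Proposition \ref{complexspeh}, each factor of $\sM(\m)$ is a direct summand of a product of the required kind. So $\sS(\m)$ is a constituent of such a product.

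If $\ell>0$, we apply this to $\tilde\m$. We obtain an induction product $\mathscr I$ of lattices over $\mathbb O$ such that $\sS(\tilde\m)$ is a constituent of ${}^pH^i(\mathscr I)\otimes\overline{\mathbb K}$ for some $i$. The reduction of the torsion-free quotient of ${}^pH^i(\mathscr I)$ is a subquotient of ${}^pH^i(\mathscr I\otimes^L_{\mathbb O}\kk)$. It contains all constituents of $\overline{\sS(\tilde\m)}$. By Theorem \ref{mainmult}(2), $\sS(\m)$ is one of them. Finally, $\mathscr I\otimes^L_{\mathbb O}\kk$ is a product of sheaves $\Aut^d_E$ and irreducible local systems on $\Coh_{(0,1)}$. \qed

\end{document}
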